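\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{\operatorname{tr}}

\title{Semiclassical limit for perturbed KdV equations after the gradient catastrophe}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the semiclassical limit of non-integrable and of viscous perturbations of the KdV equation, for general smooth initial data and at arbitrary times after the gradient catastrophe. If $\e^2$ is the coefficient of the dispersion, we prove that the weak limit of KdV: i) is unchanged by a compactly supported modification of the nonlinearity of size $o(\e)$, ii) describes small amplitude dispersive shocks, with polynomially many oscillations, of generalized KdV and Kawahara equations, iii) survives a viscosity $\nu$ if and only if $\nu=o(\e^2)$. The proofs rest on a weak stability estimate for the KdV flow which is uniform in $\e$.
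\end{abstract}

\section*{Introduction}

The subject of this paper is the Cauchy problem for the generalized KdV equations
\begin{equation}\tag{G}\label{G}
u_t+a(u)\,u_x+\delta\,u_{xxx}+\beta\,\delta^2u_{xxxxx}=0,\qquad x\in\R,
\end{equation}
where $a$ is smooth, $\beta$ is real and $\delta>0$ is small. The choice $a(u)=6u$, $\beta\neq0$ gives the Kawahara equation, and $a(u)=6u$, $\beta=0$, $\delta=\e^2$ gives KdV:
\begin{equation}\tag{K}\label{K}
u_t+6uu_x+\e^2u_{xxx}=0,\qquad u(0)=\varphi .
\end{equation}
We also treat the KdV--Burgers equation
\begin{equation}\tag{V}\label{V}
u_t+6uu_x+\e^2u_{xxx}=\nu\,u_{xx},\qquad u(0)=\varphi,\qquad \nu\geq0 .
\end{equation}
When the small parameters vanish, the last two problems reduce to the Hopf equation
\begin{equation}\tag{H}\label{H}
v_t+6vv_x=0,\qquad v(0)=\varphi,
\end{equation}
whose solution has a gradient catastrophe at the time $t_c=1/\max(-6\varphi')$. After $t_c$ the solution of \eqref{K} oscillates with wavelength of order $\e$, and only a weak limit can be expected. We ask whether this limit is peculiar to the integrable equation, or is shared by the equations close to it.\\

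Rigorous results on the semiclassical limit are of two kinds. Those of the first kind use energy estimates and do not need integrability. In this way Masoero and Raimondo \cite{MR} proved, for \eqref{G} and its analogues of higher order, strong convergence and asymptotic expansions before the catastrophe. The method does not pass $t_c$. The energy estimate for the difference of two solutions contains the factor $\exp(C\int\|u_x\|_\infty dt)$, which afterwards is of order $e^{C/\e}$, so that only exponentially small perturbations remain under control.

Those of the second kind use inverse scattering. Lax and Levermore \cite{LL} and Venakides \cite{Ve} found the weak limit of KdV at all times for suitable classes of data, and the steepest descent method gives the oscillations themselves \cite{DVZ} and the profile at the catastrophe \cite{CG}. For non-integrable equations, the description of a developed dispersive shock \cite{GP74,El} is formal.

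For \eqref{V}, rigorous work has concentrated on the convergence to \eqref{H} when viscosity prevails \cite{Sc,KL}, and on travelling waves and their stability \cite{PR,CEKS}. Formal averaging \cite{GP87,AKN} predicts that viscosity enters the modulation equations through the ratio $\nu/\e^2$. We know of no earlier proof that the Lax--Levermore limit survives a viscosity, or a non-integrable term, whose size is a power of $\e$.\\

We take a different route. Quastel and Rodriguez \cite{QRo}, following \cite{BCR,QRe}, represented the tau function of the KP equation as an exponential moment of the Airy line ensemble. Such a formula makes the logarithm of the tau function a convex functional of the initial datum. Since a bounded convex functional is Lipschitz, the conservation of the $L^2$ norm then gives a stability estimate, in the weak topology, whose constant does not depend on $\e$. To use it we need bounds on the solutions of the perturbed equations long after $t_c$, and we obtain these from new a priori estimates.

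Let $\Phi_t\varphi$ be the solution of \eqref{K}, and let $T>0$ be arbitrary. We prove the following as $\e\to0$.
\begin{itemize}
\item If $\beta=0$, $\delta=\e^2$ and $a(u)=6u+\gamma\,b(u)$, with $b\in C_c^\infty$ and $\gamma=o(\e)$, then the solution of \eqref{G} with datum $\varphi$ satisfies $u(t)-\Phi_t\varphi\rightharpoonup0$ on $[0,T]$ (Theorem \ref{thm:gkdv}).
\item Let $\beta$ be arbitrary, and let $a$ be any nonlinearity with $a'(0)\neq0$. The same holds, after rescaling, for the solution of \eqref{G} with datum $\alpha\varphi$, in the range $\alpha^{7/4}\ll\delta\ll\alpha$. Here $\e^2=\delta/\alpha$ (Theorem \ref{thm:kawahara}).
\item If $T>t_c$ and $\nu\to0$, the solution of \eqref{V} satisfies $u(t)-\Phi_t\varphi\rightharpoonup0$ on $[0,T]$ \emph{if and only if} $\nu=o(\e^2)$ (Theorems \ref{thm:visc} and \ref{thm:sharp}).
\end{itemize}
No assumption is made on the sign or shape of $\varphi$, or on the number of oscillatory phases. For the data considered in \cite{LL}, all these solutions converge to the Lax--Levermore limit.

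The third statement is sharp. We do not claim that the conditions in the first two are, and the limit after $t_c$ for a fixed non-integrable equation with a fixed datum remains open.\\

The plan of the paper is as follows. Section \ref{sec:spectral} concerns the spectral invariants of KdV, and in Section \ref{sec:convex} we derive the version of the Quastel--Rodriguez formula that we need. The stability estimate is proved in Section \ref{sec:stab}. Sections \ref{sec:gkdv} and \ref{sec:kawahara} deal with \eqref{G}, and Sections \ref{sec:visc} and \ref{sec:sharp} with \eqref{V}.

\subsection*{Notation}
Data and solutions are real, $\|\cdot\|$ is the norm of $L^2(\R)$, and $z_\pm=\max(\pm z,0)$. We always assume $0<\e\leq1$, and we write $D=\e\partial_x$. The letter $\chi$ denotes a function in $C_c^\infty(\R)$. Constants $C$ never depend on $\e,\nu,\gamma,\alpha,\delta$.

\section{Spectral functionals}\label{sec:spectral}

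For $\varphi\in H^4$, the problems \eqref{K} and \eqref{V} are globally well posed in the class $C([0,\infty);H^4)\cap C^1([0,\infty);H^1)$. So is \eqref{G} if $\beta=0$ and $a(u)=O(|u|)$ \cite{BS,Ka,MoR}. We regard all our equations as instances of
\begin{equation}\label{forced}
u_t+6uu_x+\e^2u_{xxx}=F .
\end{equation}
For a solution in the above class, a comparison of time derivatives gives
\begin{equation}\label{step}
u(t+h)=\Phi_hu(t)+hF(t)+o(h)\quad\text{in }H^1,\qquad h\downarrow0 .
\end{equation}
The flow $\Phi_t$ preserves $\|u\|$, the functionals
$$H(u)=\int\tfrac12(Du)^2-u^3,\qquad I_2(u)=\int (D^2u)^2-10u(Du)^2+5u^4,$$
and the spectrum of $D^2+u$. Denoting by $E_n$ the positive eigenvalues of this operator, we put
$$\cE(u)=\sup\operatorname{spec}(D^2+u),\qquad \cT(u)=\e\sum_nE_n^{5/2}.$$
Then $\cE(u)$ is the supremum of $\int u\psi^2-(D\psi)^2$ over unit vectors $\psi$, and $\cT(u)$ is the supremum of $\e\sum_n\big(\int u\psi_n^2-(D\psi_n)^2\big)_+^{5/2}$ over finite orthonormal families. Hence both functionals are convex and translation invariant. The first is $1$-Lipschitz on $L^\infty$. The second satisfies the Lieb--Thirring inequality \cite{LT}
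\begin{equation}\label{LT}
0\leq\cT(u)\leq C\int u_+^3,
\end{equation}
so it is locally Lipschitz on $L^3$, by part (i) of the next lemma.

\begin{Lem}\label{lem:soft}
(i) If a convex function $\cN$ on a normed space satisfies $|\cN|\leq m$ on the ball of radius $2R$, then it is $2m/R$-Lipschitz on the ball of radius $R$.

(ii) If $f_n$ is bounded in $L^\infty(0,T;L^1(\R))$ and $\partial_xf_n\to0$ in $\cD'(\R\times(0,T))$, then $f_n\to0$ in $\cD'(\R\times(0,T))$.
\end{Lem}
\begin{proof}
For (i), prolong the segment joining two given points by a length $R$ and compare slopes. In (ii), each limit point is a finite measure invariant under translations in $x$, hence zero.
\end{proof}

The Hamiltonian $H$ is not bounded below on balls of $L^2$ uniformly in $\e$. The next lemma shows that $\cT$ accounts for the whole defect. The choice of intervals in its proof is in the spirit of Damanik and Remling \cite{DR}.

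\begin{Lem}\label{lem:coercive}
There is an absolute constant $C$ such that, for all $u\in H^1$,
$$\|Du\|^2+\int|u|^3\leq C\big(H(u)+C\,\cT(u)\big).$$
\end{Lem}
\begin{proof}
By scaling and density we may take $\e=1$ and $u\in C_c^\infty$. Put $L=-\partial_x^2-u$. We first construct a Lipschitz function $\Lambda\geq0$, vanishing at infinity, with
\begin{equation}\label{Lambda}
L+\Lambda\geq0,\qquad \int(\Lambda')^2+\Lambda^3\leq C\,\cT(u).
\end{equation}
If $L\geq0$, take $\Lambda=0$. Otherwise, the lowest Dirichlet eigenvalue of $L$ on $(x-l,x+l)$ decreases in $l$ from $+\infty$ to a negative limit. So it equals $-l^{-2}$ for exactly one value $l=\ell(x)$. Call $\mathcal I(x)$ the corresponding interval. By domain monotonicity $\ell$ is $1$-Lipschitz. Moreover $\ell\geq\|u\|_\infty^{-1/2}$, and $\ell\to\infty$ at infinity.

Choose points $z_i$, $i\in\mathbb Z$, with $z_{i+1}=z_i+\ell(z_i)/4$. Choose functions $\zeta_i$ supported in $[z_{i-1},z_{i+1}]$, with $\sum\zeta_i^2=1$ and $|\zeta_i'|\leq C/\ell$. The support of $\zeta_i$ lies in $\mathcal I(z_i)$, and on it $\ell$ is comparable to $\ell(z_i)$. Therefore
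$$\langle\psi,L\psi\rangle=\sum_i\langle\zeta_i\psi,L\zeta_i\psi\rangle-\int\psi^2\sum_i(\zeta_i')^2\geq-C_0\int\ell^{-2}\psi^2 .$$
We take $\Lambda=C_0\ell^{-2}$, so that $(\Lambda')^2+\Lambda^3\leq C\ell^{-6}$.

Next, let $x_j$ minimize $\ell$ among the points whose interval is disjoint from $\mathcal I(x_1),\dots,\mathcal I(x_{j-1})$, and put $\ell_j=\ell(x_j)$. By the min-max principle $E_j\geq\ell_j^{-2}$. Thus the selection stops after finitely many steps, and $\sum\ell_j^{-5}\leq\cT(u)$. Every $\mathcal I(x)$ meets some $\mathcal I(x_j)$ with $\ell_j\leq\ell(x)$, and then $3\ell(x)\geq\ell_j+|x-x_j|$. Hence $\int\ell^{-6}\leq C\sum\ell_j^{-5}$, which proves \eqref{Lambda}.

Put $V=\Lambda-u$. Since $-\partial_x^2+V\geq0$, the equation $\psi''=V\psi$ has a positive solution. Then $w=\psi'/\psi$ is a global solution of $w'+w^2=V$. As $V\to0$ at infinity, so does $w$, for otherwise it would blow up. We have Miura's identity
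$$\tfrac12(V')^2+V^3=\tfrac12(w'')^2+5w^2(w')^2+w^6+\big(w(w')^2+\tfrac35w^5\big)' .$$
Since $(V')^2\leq2(w'')^2+8w^2(w')^2$, it gives $H(-V)\geq\frac14\|V'\|^2$. Testing the inequality $-\partial_x^2+V\geq0$ on $V_-$ gives $\int V_-^3\leq\|V'\|^2$. Consequently
$$\|V'\|^2+\int|V|^3\leq13\,H(-V).$$
Finally, by Young's inequality,
$$|H(-V)-H(u)|\leq\tfrac1{26}\Big(\|V'\|^2+\int|V|^3\Big)+C\int(\Lambda')^2+\Lambda^3 ,$$
and the lemma follows from \eqref{Lambda}.
\end{proof}

\section{Convexity of the tau function}\label{sec:convex}

The representation derived in this section is the one of Quastel and Rodriguez \cite{QRo}, for data independent of the transverse variable, and we claim no novelty for it. We include a proof of the form we need, starting from two classical facts.

The first is the inverse scattering solution of KdV \cite{Ta,Po,Ry}. Let $\e=1$, $\varphi\in C_c^\infty$, $t>0$, and fix $p\geq4+4\|\varphi\|_\infty$. Then $\Phi_t\varphi$ is a Schwartz function, equal to $2\partial_x^2\log\det(1+\Omega_{x,t})$. Here $\Omega_{x,t}$ acts on $L^2(0,\infty)$ with kernel
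\begin{equation}\label{marchenko}
\Omega_{x,t}(z,z')=\frac1{2\pi i}\int_{\operatorname{Re}\kappa=\sqrt p}\mathcal R(\kappa)\,e^{8\kappa^3t-\kappa(2x+z+z')}d\kappa .
\end{equation}
This is the Marchenko kernel, with the contour moved across the poles which give the soliton terms. The function $\mathcal R$ is the reflection coefficient at $k=i\kappa$, and for $\operatorname{Re}\kappa\geq\sqrt p$ it is the sum of its Born series
\begin{equation}\label{born}
\mathcal R(\kappa)=\frac1{2\kappa}\sum_{n\geq0}\int e^{\kappa y}\varphi\,\big[(\kappa^2-\partial_y^2)^{-1}\varphi\big]^ne^{\kappa y}\,dy .
\end{equation}

The second is the determinantal structure of the Airy line ensemble $\{\mathcal A_i(s)\}_{i\geq1}$ \cite{PS,Jo,BCR}. Given finitely many times $s_j$ and a bounded function $q$ of compact support,
\begin{equation}\label{dpp}
\mathbb E\prod_{i,j}\big(1+q(s_j,\mathcal A_i(s_j))\big)=\det(1+qK)_{L^2(\{s_j\}\times\R)} .
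\end{equation}
The kernel $K(s,\xi;s',\xi')$ is the integral of $e^{-z(s-s')}\Ai(\xi+z)\Ai(\xi'+z)$ over $z>0$ if $s\geq s'$, and minus its integral over $z<0$ if $s<s'$.

\begin{Thm}\label{thm:convex}
For every $\e$, $x$ and $t>0$, the functional
$$S(\varphi)=\int_x^\infty(y-x)\,(\Phi_t\varphi)(y)\,dy$$
is convex on $C_c^\infty(\R)$.
\end{Thm}
\begin{proof}
By scaling and translation we may assume $\e=1$, $x=0$, $t=1/12$. Then $S=2\log\det(1+\Omega)$, where $\Omega=\Omega_{0,1/12}$. For $\Delta>0$, let $r$ run over the points of $\Delta\mathbb Z$ with $|r|\leq1/\Delta$, and set
$$Z_\Delta(\varphi)=\mathbb E\exp\Big(\Delta\sum_r\sum_i\varphi\big(r^2-\mathcal A_i(-r)\big)\Big).$$
By H\"older's inequality $\log Z_\Delta$ is convex. So it suffices to prove that $Z_\Delta\to\det(1+\Omega)$ as $\Delta\to0$.

Let $\Gamma$ be the hyperbola $\kappa=\sqrt{p+i\eta}$, $\eta\in\R$, and put
$$A(r,\xi)=\frac1{2\pi i}\int_\Gamma e^{\kappa^3/3+r\kappa^2-\kappa\xi}d\kappa=e^{\frac23r^3+r\xi}\Ai(\xi+r^2).$$
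For $r>r'$, the integral $\int_\R A(r,z-y)A(-r',z-y')\,dz$ is the heat kernel $e^{(r-r')\partial^2}(y,y')$; see \cite{Jo}. Hence, after conjugation by $e^{\frac23r^3-ry}$, the kernel $K(-r,r^2-y;-r',r'^2-y')$ becomes
$$\int_0^\infty A(r,z-y)A(-r',z-y')\,dz-\mathbf 1_{r>r'}\,e^{(r-r')\partial^2}(y,y').$$
We restrict $y,y'$ to a bounded interval $Y$ containing the support of $\varphi$. The first term is then a product $A_1A_2$ of Hilbert--Schmidt operators, which factors through $L^2(0,\infty)$. The second is $-G$, with $G$ of trace class and strictly triangular in $r$. With $q=e^{\Delta\varphi}-1$, formula \eqref{dpp} gives
$$Z_\Delta=\det(1-qG+qA_1A_2)=\det(1+\Omega_\Delta),\qquad \Omega_\Delta=A_2(1-qG)^{-1}qA_1 .$$
Put $f_z(r)=e^{-pr}A(r,z-\cdot)$ and $P(r)=e^{r(\partial^2-p)}$. Expanding the inverse, we find
\begin{equation}\label{dyson}
\Omega_\Delta(z,z')=\sum_{n\geq0}\ \sum_{r_0>\dots>r_n}\big\langle f_z(-r_0),\,qP(r_0-r_1)q\cdots P(r_{n-1}-r_n)\,q\,f_{z'}(r_n)\big\rangle .
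\end{equation}

The Fourier transform of $f_z$ with respect to $r$ is
$$\hat f_z(\eta,y)=\frac{1}{2\kappa}\,e^{\kappa^3/3-\kappa(z-y)},\qquad\kappa=\sqrt{p+i\eta}.$$
This is a Schwartz function of $\eta$, and $\operatorname{Re}\kappa\geq2$. Therefore $\|f_z(r)\|_{L^2(Y)}\leq Ce^{-z}(1+r^2)^{-1}$ for $z\geq0$. Moreover $\sum_{m\geq1}\|P(m\Delta)\|\leq1/(p\Delta)$, and $\|q\|_\infty\leq p\Delta/2$ for small $\Delta$. So the $n$-th term of \eqref{dyson} is bounded by $C2^{-n}e^{-z-z'}$.

Since $q/\Delta\to\varphi$ uniformly, this term is a Riemann sum. It converges to the corresponding integral over $r_0>\dots>r_n$, with $\varphi$ in place of $q$. That integral is the value at $0$ of a convolution in $r$, and the Fourier transform of $\mathbf 1_{r>0}P(r)$ is $(\kappa^2-\partial^2)^{-1}$. Summing over $n$ and using \eqref{born}, we obtain
$$\lim_{\Delta\to0}\Omega_\Delta(z,z')=\frac1{2\pi}\int_\R\mathcal R(\kappa)\,e^{\frac23\kappa^3-\kappa(z+z')}\frac{d\eta}{2\kappa}=\frac1{2\pi i}\int_\Gamma\mathcal R(\kappa)\,e^{\frac23\kappa^3-\kappa(z+z')}d\kappa .$$
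Between $\Gamma$ and the line $\operatorname{Re}\kappa=\sqrt p$ we have $|\mathcal R|\leq Ce^{C\operatorname{Re}\kappa}$ and $\operatorname{Re}\kappa^3\leq(p-2(\operatorname{Im}\kappa)^2)\operatorname{Re}\kappa$. So the contour can be moved, and the limit is \eqref{marchenko}. By Hadamard's inequality and dominated convergence, the Fredholm series converge as well.
\end{proof}

\section{Uniform stability of the KdV flow}\label{sec:stab}

We now turn convexity into a stability estimate.

\begin{Thm}\label{thm:stab}
Let $u\in C([0,T];H^4)\cap C^1([0,T];L^2)$ solve \eqref{forced}, and let $\varphi\in H^4$. Suppose that $\|u(t)\|\leq R$ on $[0,T]$ and $\|\varphi\|\leq R$. Then, for $0\leq t\leq T$,
$$\Big|\int\chi\,\big(u(t)-\Phi_t\varphi\big)\Big|\leq C_\chi\big(1+t(1+R)\big)\Big(\|u(0)-\varphi\|+\int_0^t\|F(s)\|\,ds\Big),$$
where $C_\chi$ depends on $\chi$ only.
\end{Thm}
\begin{proof}
Let $\theta$ be a function which vanishes near $-\infty$, with $0\leq\theta''\in C_c^\infty$. Define
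$$\cN(\varphi)=\int_0^t\!\!\int 3\theta'\,(\Phi_s\varphi)^2+\e^2\theta'''\,\Phi_s\varphi\ dx\,ds .$$
For $\varphi\in C_c^\infty$, the equation gives $\cN(\varphi)=\int\theta\,\Phi_t\varphi-\int\theta\varphi$. The first term is the integral of the functionals $S$ against $\theta''(x)\,dx$, and the second is linear. By Theorem \ref{thm:convex} and continuity, $\cN$ is convex on $H^4$. Conservation of the $L^2$ norm gives
$$|\cN(\varphi)|\leq t\big(3\|\theta'\|_\infty\|\varphi\|^2+\|\theta'''\|\,\|\varphi\|\big).$$
By Lemma \ref{lem:soft}(i), $\cN$ is $Ct(1+R)$-Lipschitz for the $L^2$ norm on the ball of radius $R$. Every $\chi$ is a difference $\theta_1-\theta_2$ of two such functions, and then $\int\chi\,\Phi_t\varphi=\int\chi\varphi+\cN_1(\varphi)-\cN_2(\varphi)$. This proves the theorem when $F=0$.

In general, put $h=t/n$ and $s_j=jh$, and write
$$u(t)-\Phi_tu(0)=\sum_{j=1}^{n}\Big(\Phi_{t-s_j}u(s_j)-\Phi_{t-s_j}\Phi_hu(s_{j-1})\Big).$$
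The usual energy estimate gives
$$\|u(s_j)-\Phi_hu(s_{j-1})\|\leq e^{3hM}\int_{s_{j-1}}^{s_j}\|F\|\,ds,\qquad M=\sup|u_x|<\infty .$$
We apply the case $F=0$ to each term of the sum, and let $n\to\infty$ with $\e$ fixed. The factor $e^{3hM}$ tends to $1$.
\end{proof}

\begin{Cor}\label{cor:LL}
Let $u^\e$ be solutions of \eqref{forced} as above, with $u^\e(0)=\varphi$ and $\int_0^T\|F^\e\|\,dt\to0$ as $\e\to0$. Then:
\begin{itemize}
\item[(i)] $u^\e(t)-\Phi_t\varphi\rightharpoonup0$ in $L^2$, uniformly in $t\in[0,T]$;
\item[(ii)] $(u^\e)^2-(\Phi_t\varphi)^2\to0$ in $\cD'(\R\times(0,T))$;
\item[(iii)] if $\varphi_\e\in H^4$ tends to $\varphi$ in $L^2$ and $\Phi_t\varphi_\e\rightharpoonup\bar u(t)$, then $u^\e(t)\rightharpoonup\bar u(t)$.
\end{itemize}
\end{Cor}
\begin{proof}
Since $\|u^\e(t)\|\leq\|\varphi\|+\int_0^T\|F^\e\|\,dt$, parts (i) and (iii) follow from the theorem. For (ii), subtract the two equations and apply Lemma \ref{lem:soft}(ii).
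\end{proof}

Thus the oscillations of $u^\e$ have the same mean and the same variance as those of KdV. For single-bump data, a family $\varphi_\e$ as in (iii) is constructed in \cite{LL}, and $\bar u$ is the Lax--Levermore limit. In each of the next three sections we verify the hypothesis of the corollary.

\section{Perturbations of the nonlinearity}\label{sec:gkdv}

Here the spectrum of $D^2+u$ is no longer conserved. We use convexity to control its drift.

\begin{Thm}\label{thm:gkdv}
Let $b\in C_c^\infty(\R)$, $\varphi\in H^4$, $T>0$ and $|\gamma|\leq\e$. The solution of
$$u_t+\big(6u+\gamma\,b(u)\big)u_x+\e^2u_{xxx}=0,\qquad u(0)=\varphi,$$
satisfies, for $0\leq t\leq T$,
$$\e\|u_x(t)\|\leq C,\qquad \Big|\int\chi\,\big(u(t)-\Phi_t\varphi\big)\Big|\leq C\,\frac{|\gamma|}{\e}.$$
In particular, Corollary \ref{cor:LL} applies if $\gamma=o(\e)$.
\end{Thm}
\begin{proof}
Let $B'=b$ and $\mathcal B'=B$, with $B(0)=\mathcal B(0)=0$. The quantities $\|u\|$ and $H(u)-\gamma\int\mathcal B(u)$ are conserved, and $|\mathcal B(u)|\leq Cu^2$. So $H(u(t))\leq C$.

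Equation \eqref{forced} holds with $F=-Dq$, where $q=\gamma\e^{-1}B(u)$. Since $B$ is bounded and Lipschitz, $q^2\leq C|u|$. For every $\psi\in H^1$ we have
$$-\int\psi^2Dq=2\int q\,\psi\,D\psi\leq\tfrac12\|D\psi\|^2+2\int q^2\psi^2 .$$
Thus $D^2+u-Dq\leq\frac12D^2+u+2q^2$, and \eqref{LT} gives $\cT(u-Dq)\leq C\int|u|^3$. By \eqref{step}, and the convexity and local Lipschitz continuity of $\cT$,
$$\cT(u(t+h))\leq(1-h)\,\cT(\Phi_hu(t))+h\,\cT\big(\Phi_hu(t)-Dq(t)\big)+o(h).$$
As $\cT(\Phi_hu)=\cT(u)\geq0$, the upper right derivative of $\cT(u(t))$ is at most $C\int|u|^3$. By Lemma \ref{lem:coercive} this is at most $C(1+\cT(u(t)))$.

Initially $\cT$ is bounded, by \eqref{LT}. Gronwall's lemma bounds it on $[0,T]$, and Lemma \ref{lem:coercive} gives $\|Du\|\leq C$. Hence $\|F\|\leq C|\gamma|/\e$, and Theorem \ref{thm:stab} completes the proof.
\end{proof}

\section{Dispersive shocks of small amplitude}\label{sec:kawahara}

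We now fix $a$ and $\beta$ in \eqref{G}, and take the datum $\alpha\varphi$ with $\alpha>0$ small. If $a'(0)\neq0$, a Galilean transformation and a rescaling of $u$ reduce us to $a(0)=0$, $a'(0)=6$. The catastrophe occurs at a time of order $1/\alpha$, and the effective semiclassical parameter is $\e=(\delta/\alpha)^{1/2}$.

The fifth derivative causes a difficulty: along \eqref{G}, the estimates for the higher KdV integrals lose a derivative. We remove the loss by a cubic correction, as in \cite{CKSTT}. This requires dividing by the resonance function, which has real zeros when $\beta>0$. The following algebraic lemma makes the division exact for both signs of $\beta$.

\begin{Lem}\label{lem:weight}
Let $\omega(\xi)=\xi^3-\beta\xi^5$. There is a polynomial $p$, positive on $[0,\infty)$ and with $p(0)=1$, such that $f(\xi)=\xi^{11}p(\xi^2)$ has the following property: on the plane $\xi_1+\xi_2+\xi_3=0$, the polynomial $\sum f(\xi_i)$ is divisible by $\sum\omega(\xi_i)$.
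\end{Lem}
\begin{proof}
Symmetric polynomials on this plane are polynomials in $e=\xi_1\xi_2\xi_3$ and $\rho=\sum\xi_i^2$, and
$$\sum\omega(\xi_i)=e\,\big(3-\tfrac52\beta\rho\big).$$
For any odd $f$, the sum $\sum f(\xi_i)$ is divisible by $e$. If $\beta=0$ we take $p=1$.

Let $\beta\neq0$. We need the sum to vanish also for $\rho=6/(5\beta)$. For this value, the $\xi_i$ are the three complex roots of $Z(\xi)=e$, where $Z(\xi)=\xi^3-\frac{3}{5\beta}\xi$. For a polynomial $g$, let $(\tr g)(e)$ be the sum of $g$ over these roots; it is a polynomial in $e$. The requirement is $\tr f=0$. It holds for $\xi\,h(Z(\xi))$, for every polynomial $h$.

If $\beta<0$, a multiple of $\xi Z^{10}$ has all the required properties.

If $\beta>0$, then $Z$ has real zeros $\pm\xi_*\neq0$. Choose an odd polynomial $g$ with $g=O(\xi^{13})$ at $0$ and $g=1+O((\xi-\xi_*)^{13})$ at $\xi_*$. For small $e$ the roots are $O(e)$ and $\pm\xi_*+O(e)$, so $\tr g=O(e^{13})$. Hence $f_0=g-\frac13(\tr g)\circ Z$ is odd, with
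$$\tr f_0=0,\qquad f_0=O(\xi^{13}),\qquad f_0(\xi_*)=1 .$$
Put $f=f_0+M\xi Z^{10}(1+Z^2)^N$. The quotient $f/\xi^{11}$ is positive near $\pm\xi_*$ for all $M\geq0$. It is positive elsewhere if first $N$ and then $M$ are taken large. It remains to normalize $f$.
\end{proof}

\begin{Thm}\label{thm:kawahara}
Let $a(0)=0$, $a'(0)=6$, $\beta\in\R$, $\varphi\in H^\infty$ and $T>0$. There is $c>0$ with the following property. If $\e=(\delta/\alpha)^{1/2}\leq1$ and $\alpha\leq c\,\e^{8/3}$, the solution of \eqref{G} with datum $\alpha\varphi$ exists up to the time $T/\alpha$, and $U(t)=\alpha^{-1}u(t/\alpha)$ satisfies
$$\Big|\int\chi\,\big(U(t)-\Phi_t\varphi\big)\Big|\leq C\,\alpha\,\e^{-8/3},\qquad0\leq t\leq T .$$
In particular, Corollary \ref{cor:LL} applies to $U$ if $\alpha^{7/4}\ll\delta\ll\alpha$.
\end{Thm}
\begin{proof}
Put $U(x,t)=\e^{-2/3}W(y,s)$, with $y=\e^{-4/3}x$ and $s=\e^{-2}t$, and let $\mu=\alpha\e^{-2/3}$. This scaling preserves the $L^2$ norm, and the equation becomes
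\begin{equation}\label{W}
W_s+6WW_y+W_{yyy}=-\mu\big(\beta\,\partial_y^5W+g(W)W_y\big).
\end{equation}
Here $g(z)=\mu^{-2}(a(\mu z)-6\mu z)$ is bounded with its derivatives on bounded sets, uniformly in $\mu\leq1$. The datum is bounded in every $H^k$, and $\|W\|$ is conserved.

We claim that $\|W(s)\|_{H^5}\leq C$ for $s\leq T/\e^2$, provided $\mu/\e^2=\alpha\e^{-8/3}$ is small. By the local theory \cite{Ka,MR}, the solution then exists up to that time. Moreover $U$ solves \eqref{forced} with $\int_0^T\|F\|\,dt\leq C\mu/\e^2$, and Theorem \ref{thm:stab} gives the result.

To prove the claim, take $p$ from Lemma \ref{lem:weight} and let $d$ be its degree. Put
$$Q=\int\xi^{10}p(\mu\xi^2)\,|\hat W|^2d\xi,\qquad X=\sum_{j=0}^d\mu^j\|W\|_{H^{5+j}}^2 .$$
Since $p$ is positive, $X\leq C(Q+\|W\|^2)$. For a symmetric polynomial $\sigma$, let $\Lambda(\sigma)$ be the integral of $\sigma\,\hat W(\xi_1)\hat W(\xi_2)\hat W(\xi_3)$ over the plane $\sum\xi_i=0$. We use the following two facts.
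\begin{itemize}
\item The derivative of $Q$ along $-6WW_y$ is $\Lambda\big(ic_0\sum\xi_i^{11}p(\mu\xi_i^2)\big)$, with a real constant $c_0$.
\item The linear part of \eqref{W} preserves $Q$, and along it the derivative of $\Lambda(\sigma)$ is $\Lambda\big(i\sigma\sum(\xi_i^3-\beta\mu\xi_i^5)\big)$.
\end{itemize}
These two cubic expressions cancel if
$$\sigma=\sigma_\mu=-c_0\,\frac{\sum\xi_i^{11}p(\mu\xi_i^2)}{\sum(\xi_i^3-\beta\mu\xi_i^5)} .$$
By Lemma \ref{lem:weight} and homogeneity, $\sigma_\mu$ is a polynomial. Thus $\Lambda(\sigma_\mu)=\sum_{j=0}^d\mu^jC_j$, where $C_j$ is the integral of a cubic differential polynomial with $8+2j$ derivatives.

Let $I_5$ be the KdV integral with quadratic part $\|\partial_y^5W\|^2$. Its monomials of degree $n$ contain $14-2n$ derivatives, and its cubic part is necessarily $C_0$. Write $I_5=\|\partial_y^5W\|^2+C_0+I'$, and define
$$\mathcal J=Q+\Lambda(\sigma_\mu)+I' .$$

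We use the standard consequence of integration by parts and of the Gagliardo--Nirenberg inequalities: if $G$ is smooth, $l\geq2$, $n\geq2$ and $j_1+\dots+j_n\leq2l+1$, then
\begin{equation}\label{tame}
\Big|\int G(W)\,\partial_y^{j_1}W\cdots\partial_y^{j_n}W\Big|\leq C(\|W\|_{H^2})\,\|W\|_{H^l}^2 .
\end{equation}
By the choice of $\sigma_\mu$, and since $I_5$ is conserved by KdV, only the following terms remain in $d\mathcal J/ds$.
\begin{itemize}
\item The derivative of $I'$ along $-\mu\beta\,\partial_y^5W$. It has a factor $\mu$ and at most $11$ derivatives.
\item The derivative of $\mu^jC_j$, $j\geq1$, along $-6WW_y$. It has a factor $\mu^j$ and $9+2j$ derivatives.
\item The derivative of $\mathcal J$ along $-\mu g(W)W_y$. Its terms have a factor $\mu^{1+j}$ and at most $11+2j$ derivatives, with $0\leq j\leq d$.
\end{itemize}
As long as $X\leq M$, estimate \eqref{tame} bounds each of these by $C(M)\mu$. It gives the same bound for $\mu^jC_j$ when $j\geq1$. Furthermore, by the Gagliardo--Nirenberg inequalities, $|C_0|+|I'|\leq C(1+\|\partial_y^5W\|^{17/10})$, with $C$ depending on $\|\varphi\|$ only. Hence
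$$X(s)\leq C_1+C(M)\,\mu\,(1+s),$$
with $C_1$ independent of $M$. We take $M=2C_1+X(0)+1$. A continuity argument gives $X\leq M$ for $s\leq T/\e^2$ when $\mu/\e^2$ is small, which proves the claim.
\end{proof}

\section{Small viscosity}\label{sec:visc}

To apply Theorem \ref{thm:stab} to \eqref{V} we must estimate $\nu u_{xx}$. The dissipation of $H$ contains this quantity, together with a cubic term of the same order and of indefinite sign. We first show that a bound on the spectrum keeps the cubic term in check, however large $u$ may be.

\begin{Lem}\label{lem:ineq}
If $u\in H^2$ and $\lambda>\cE(u)$, then
$$\int(D^2u)^2+8(\lambda-u)(Du)^2\geq0 .$$
\end{Lem}
\begin{proof}
We may take $\e=1$ and $u\in C_c^\infty$. Put $V=\lambda-u$. The solution of $\psi''=V\psi$ which equals $e^{\sqrt\lambda x}$ near $-\infty$ has no zeros. So $w=\psi'/\psi$ is bounded and satisfies $w'+w^2=V$, and $w'\to0$ at infinity. Put
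$$z=V',\qquad P=(w')_-,\qquad \Theta=-2wz^2-6P^2z-12wP^3 .$$
The function $\Theta$ is $C^1$ and vanishes at infinity. So it suffices to show that $\Xi=(z')^2+8Vz^2+\Theta'$ is nonnegative.

Where $P=0$ we have $w'\geq0$, and
$$\Xi=(z'-2wz)^2+(6w'+4w^2)z^2\geq0 .$$
Where $P>0$ we have $w'=-P$ and $P'=-z-2wP$, and a direct computation gives
$$\Xi=(z'-2wz-3P^2)^2+(4w^2z^2+3P^4)+6P(z^2+12w^2P^2)+48\,wzP^2 .$$
The second and third terms are at least $4\sqrt3\,|wz|P^2$ and $24\sqrt3\,|wz|P^2$ respectively. Since $28\sqrt3>48$, the sum is nonnegative.
\end{proof}

\begin{Thm}\label{thm:visc}
Let $\varphi\in H^4$ and $\nu\geq0$, and let $u$ solve \eqref{V}. Then, for all $t\geq0$,
\begin{equation}\label{apriori}
\|Du(t)\|^2+\int|u(t)|^3+\nu\e^2\int_0^t\|u_{xx}\|^2ds\leq C,
\end{equation}
and
$$\Big|\int\chi\,\big(u(t)-\Phi_t\varphi\big)\Big|\leq C(1+t)\,\frac{\sqrt{\nu t}}{\e}.$$
The constants do not depend on $t$. In particular, Corollary \ref{cor:LL} applies if $\nu=o(\e^2)$.
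\end{Thm}
\begin{proof}
By \eqref{step}, $u(t+h)=e^{\nu h\partial_x^2}\Phi_hu(t)+o(h)$ in $H^1$. The heat semigroup is an average of translations, so by Jensen's inequality it does not increase $\cE$ or $\cT$. These functionals are conserved by $\Phi_h$ and locally Lipschitz on $H^1$. Hence they are nonincreasing along \eqref{V}. With $\lambda=\|\varphi\|_\infty+1$, we obtain
\begin{equation}\label{spec}
\cE(u(t))<\lambda,\qquad\cT(u(t))\leq C .
\end{equation}
We have $\frac d{dt}\|u\|^2=-2\nu\|u_x\|^2$ and, by Lemma \ref{lem:ineq},
\begin{equation}\label{lyap}
\frac d{dt}\big(H(u)+3\lambda\|u\|^2\big)=-\nu\int\e^2u_{xx}^2+6(\lambda-u)u_x^2\leq-\frac{\nu\e^2}4\|u_{xx}\|^2 .
\end{equation}
Together with \eqref{spec} and Lemma \ref{lem:coercive}, this gives \eqref{apriori}. By the Cauchy--Schwarz inequality, $\int_0^t\|\nu u_{xx}\|\,ds\leq C\sqrt{\nu t}/\e$, and Theorem \ref{thm:stab} applies.
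\end{proof}

\section{Optimality of the viscous threshold}\label{sec:sharp}

Let $v$ be the entropy solution of \eqref{H}. We recall from \cite{Da} that $v=\bar h_x$, where $\bar h$ is the Hopf--Lax solution of
\begin{equation}\label{HJ}
\bar h_t+3\bar h_x^2=0,\qquad\bar h(x,0)=\int_0^x\varphi .
\end{equation}
This is the only uniformly continuous viscosity solution \cite{Is}. For $t>t_c$ the function $v(t)$ has jumps, and these dissipate energy, so that $\|v(t)\|<\|\varphi\|$.

With $r=\e^2u_{xx}-\nu u_x$, the solutions of \eqref{V} obey the balance laws
\begin{equation}\label{balance}
u_t+(3u^2+r)_x=0,\qquad (u^2)_t+(4u^3+2ur-\e^2u_x^2)_x=-2\nu u_x^2 .
\end{equation}
We need a lemma on solutions that do not oscillate. The test function in its proof is due to De Lellis, Otto and Westdickenberg \cite{DOW}.

\begin{Lem}\label{lem:entropy}
Suppose that, along a sequence $\e,\nu\to0$, the solutions of \eqref{V} satisfy $\int_0^T(\|Du\|^2+\|D^2u\|^2)\,dt\to0$. Then $u\to v$ in $\cD'(\R\times(0,T))$.
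\end{Lem}
\begin{proof}
Since $2\nu\int_0^T\|u_x\|^2dt\leq\|\varphi\|^2$, we have $r\to0$ in $L^2(\R\times(0,T))$. Define $h$ by $h_x=u$, $h_t=-3u^2-r$ and $h(0,0)=0$. Then $h$ is uniformly $\frac12$-H\"older in $x$. Averaging the equation for $h_t$ over short intervals in $x$ gives a uniform modulus of continuity in $t$ as well. So a subsequence converges locally uniformly to a uniformly continuous function $\bar h$. We show that $\bar h$ is a viscosity solution of \eqref{HJ}.

By convexity, $\bar h_t+3\bar h_x^2\leq0$ in distributions. Mollifying, we see that $\bar h$ is a viscosity subsolution.

Suppose that it is not a supersolution. Then, for some smooth $g$, the function $\bar h-g$ has a strict local minimum, equal to $0$, at an interior point where $g_t+3g_x^2=-2c<0$. A Galilean transformation preserves \eqref{balance}, so we may assume that $g_x=0$ at this point. Take a box $\mathcal O$ around it on which $g_t\leq-c$ and $4|g_x|\leq\sqrt c$, and on whose boundary $\bar h-g>0$.

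Let $\Psi\geq0$ be smooth and nonincreasing, with $\Psi'(0)<0$ and $\Psi=0$ on $[m,\infty)$. If $m>0$ is small, $\Psi(h-g)$ vanishes near $\partial\mathcal O$ for all small $\e$. Put $\omega=-\Psi'(h-g)\geq0$. Testing the second law \eqref{balance} with $\Psi(h-g)$ gives
$$\iint_{\mathcal O}\omega\,\big(u^4-g_tu^2-4g_xu^3\big)\leq\iint_{\mathcal O}\omega\,\big(-u^2r+2g_xur-\e^2g_xu_x^2+\e^2uu_x^2\big).$$
The left side is at least $\frac12\iint\omega(u^4+cu^2)$. On the right, the second and third terms tend to zero. The last one equals
$$-\tfrac12\iint\omega\,u^2D^2u-\tfrac12\e^2\iint\omega_x\,u^2u_x .$$
On $\mathcal O$ we have $|\omega_x|\leq C(1+|u|)$ and $u^2\leq C(1+\|u_x\|)$. So the integral containing $\omega_x$ is bounded by $C\e^2\int(1+\|u_x\|)\|u_x\|\,dt$, which tends to zero. The two remaining terms are bounded by $\frac12\iint\omega u^4+C\iint(r^2+(D^2u)^2)$. We conclude that $\iint\omega u^2\to0$.

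On the other hand,
$$0=\iint_{\mathcal O}\partial_t\Psi(h-g)=\iint_{\mathcal O}\omega\,(3u^2+r+g_t),$$
whence $\iint\omega\to0$. This is impossible, because $\omega$ converges uniformly to $-\Psi'(\bar h-g)$, which is positive near the minimum.
\end{proof}

\begin{Thm}\label{thm:sharp}
Let $0\neq\varphi\in H^4$ and $T>t_c$, and let $\nu=\nu(\e)\to0$ as $\e\to0$. The solution of \eqref{V} satisfies $u-\Phi_t\varphi\to0$ in $\cD'(\R\times(0,T))$ if and only if $\nu/\e^2\to0$.
\end{Thm}
\begin{proof}
Sufficiency is contained in Theorem \ref{thm:visc}. Write $\tilde u=\Phi_t\varphi$, and suppose that $u-\tilde u\to0$ along a sequence on which $\nu\geq c\,\e^2$, with $c>0$. The second law \eqref{balance} can be written as
\begin{equation}\label{energy}
(u^2)_t+J_x+\e^2(u^2)_{xxx}-\nu(u^2)_{xx}=-2\nu u_x^2,\qquad J=4u^3-3(Du)^2 .
\end{equation}
By \eqref{apriori}, $J$ is bounded in $L^1(\R)$, and so is the corresponding flux $\tilde J$ of $\tilde u$.

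Let $\zeta_L(x)=\zeta(x/L)^2$, where $\zeta$ is smooth, $0\leq\zeta\leq1$, and $\zeta$ equals $0$ near the origin and $1$ near infinity. Testing \eqref{energy} with $\zeta_L$ shows that
\begin{equation}\label{tight}
\sup_{t\leq T}\int\zeta_L\,(u^2+\tilde u^2)\to0\quad\text{as }L\to\infty,\ \text{uniformly in }\e .
\end{equation}

We first show that no energy is dissipated. The first law \eqref{balance} and Lemma \ref{lem:soft}(ii) give $u^2-\tilde u^2\to0$ in $\cD'$. By \eqref{tight}, $\|u(t)\|^2-\|\varphi\|^2\to0$ in $\cD'(0,T)$. Since $\|u(t)\|$ is nonincreasing and $\nu\geq c\,\e^2$, for every $T'<T$ we have
\begin{equation}\label{nodiss}
\nu\int_0^{T'}\|u_x\|^2dt\to0,\qquad\int_0^{T'}\|Du\|^2dt\to0 .
\end{equation}
Then \eqref{energy} and Lemma \ref{lem:soft}(ii) give $J-\tilde J\to0$ in $\cD'$.

Next we integrate this relation over the whole line, which requires control of the tails. By Lemma \ref{lem:ineq},
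$$4\int\tilde u(D\tilde u)^2\leq\tfrac12\|D^2\tilde u\|^2+4\lambda\|D\tilde u\|^2,$$
while $6\int\tilde u(D\tilde u)^2=-3\int\tilde u^2D^2\tilde u$. Therefore
$$I_2(\varphi)=I_2(\tilde u)\geq\tfrac12\|D^2\tilde u\|^2-3\|D^2\tilde u\|\,\|\tilde u^2\|+5\|\tilde u^2\|^2-C .$$
The quadratic form on the right is positive definite, so $\|D^2\tilde u\|$ and $\|\tilde u^2\|$ are bounded. Interpolating with \eqref{tight}, we find that $\int\zeta_L|\tilde J|\to0$ as $L\to\infty$, uniformly in $\e$ and $t\leq T$. For $J$ we need only an upper bound. We test the inequality $\cE(u)<\lambda$ on $\zeta_L^{1/2}u_+$, and get
$$\tfrac14\int\zeta_LJ\leq\int\zeta_Lu_+^3\leq\lambda\int\zeta_Lu^2+2\|Du\|^2+CL^{-2}.$$
In view of \eqref{tight} and \eqref{nodiss}, for every $0\leq\eta\in C_c^\infty(0,T)$ we obtain
\begin{equation}\label{flux}
\limsup\int\eta(t)\int(J-\tilde J)\,dx\,dt\leq0 .
\end{equation}

Now $\int J=-4H(u)-\|Du\|^2$, and $H(\tilde u)=H(\varphi)$. So \eqref{lyap} gives
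$$\int(J-\tilde J)\,dx\geq\nu\e^2\int_0^t\|u_{xx}\|^2ds-12\lambda\big(\|\varphi\|^2-\|u(t)\|^2\big)-\|Du(t)\|^2 .$$
By \eqref{nodiss}, the last two terms do not contribute to \eqref{flux}. Since $\nu\geq c\,\e^2$, it follows that $\int_0^{T'}\|D^2u\|^2dt\to0$ for every $T'<T$.

Choose $T'\in(t_c,T)$. By Lemma \ref{lem:entropy}, $u\to v$ in $\cD'(\R\times(0,T'))$. Once more, the first law \eqref{balance} and Lemma \ref{lem:soft}(ii) give $u^2\to v^2$ in $\cD'$. By \eqref{tight} and \eqref{nodiss}, $\|v(t)\|=\|\varphi\|$ for almost every $t<T'$. This contradicts the loss of energy after $t_c$.
\end{proof}

\end{document}
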